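\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\kk}{\mathsf k}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Ricci flow on point clouds]{Ollivier's Ricci Flow on Point Clouds Converges to Hamilton's Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Draw $n$ independent points from a closed submanifold $\Sigma$ of Euclidean space and join nearby points by edges. Repeatedly replace the length of each edge by the $L^1$ transportation distance between random walks started at its endpoints. We show that, for suitably normalized walks, this Ollivier--Ricci flow converges almost surely to the Ricci flow of $\Sigma$. The convergence holds in every dimension, on every compact time interval before the first singularity, and at a rate polynomial in $n$. The proof combines a high order approximation by Finsler metrics with a discrete form of DeTurck's trick.
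\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A large data set in $\R^N$ is often modelled as a random sample from a submanifold $\Sigma^d$, and manifold learning asks how much of the geometry of $\Sigma$ can be computed from the sample. Ache and Warren \cite{AW} showed that the Ricci curvature can be. They also reported experiments in which the distances in a data set were evolved by a coarse version of this curvature.

The best known evolution of this kind is due to Ollivier. He defined a coarse Ricci curvature by optimal transport \cite{O09}, proposed to let distances shrink at the rate it prescribes, with the random walk either fixed or evolving, and asked what can be said about the result \cite[Problem N]{O10}. In the discrete-time form of Ni, Lin, Luo and Gao \cite{NLLG}, this flow has become a standard tool in network analysis. Its name rests on an analogy with Hamilton's equation \cite{H82}
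\begin{equation}\label{RF}
\partial_tg=-2\Ric_g .
\end{equation}
In this paper we prove that \eqref{RF} is its continuum limit on random geometric graphs, for an explicit choice of random walks. The construction is as follows.

\begin{itemize}
\item \textbf{Input:} the pairwise distances of $n$ points, and a parameter $h>0$.
\item \textbf{Output:} edge lengths $w_0,w_1,\dots$ on a fixed neighborhood graph, with $w_{j+1}=(1-\kappa_j)w_j$. Here $\kappa_j$ is Ollivier's curvature for random walks computed from $w_j$.
\end{itemize}

The method has the following features.
\begin{itemize}
\item It uses no coordinates, tangent spaces or triangulation, and the graph is never modified.
\item The sampling density is unknown and need not be uniform. The dimension enters only in converting the number of steps into time.
\item There is no restriction on the sign of the curvature or on the length of the time interval, as long as the Ricci flow stays smooth.
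\end{itemize}

Our main result is stated in full as Theorem \ref{main} in Section \ref{results}.

\begin{thmx}[Approximation of the Ricci flow]
Let $\Sigma^d\subset\R^N$, $d\geq2$, be a smooth closed connected submanifold, sampled i.i.d.\ from a smooth positive density. Suppose that the Ricci flow $g(t)$ of the induced metric exists on $[0,T]$. One can choose $h$ to be a negative power of $n$ so that, almost surely, the graph distances of the Ollivier--Ricci flow converge to the distances of $g(t)$, uniformly in the points and in $t\in[0,T]$. The rescaled coarse curvatures converge to $\Ric_{g(t)}$.
\end{thmx}

The closest earlier results concern a single instant of time. Van der Hoorn, Lippner, Trugenberger and Krioukov \cite{HLTK} proved that Ollivier's curvature of a random geometric graph converges to Ricci curvature. Like us, they allow walks whose range is much larger than an edge. Garc\'ia Trillos and Weber \cite{GTW} obtained nonasymptotic estimates and global lower bounds. The graph flow itself has been studied on a fixed graph, where the questions are existence, uniqueness and long-time behavior \cite{BLLWY,LM}. Gigli and Mantegazza \cite{GM} used quadratic transport of heat kernels to construct a deformation of a smooth metric that is tangent to \eqref{RF} at $t=0$. The Wasserstein transform of \cite{JMSW} is related to \eqref{RF} by a first order computation as well. For finite element approximation of Ricci flow on surfaces, see \cite{GGL}. We know of no earlier theorem identifying a continuum limit of Ollivier's flow.

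Consistency of the curvature does not imply convergence of the flow. The number of steps is of order $1/h$, and each step takes the errors of the previous one as input. One must show that a step amplifies errors by at most $1+O(h)$, although the objects are finite metric spaces and the limit equation is only weakly parabolic. Our proof has three ingredients.

First, we follow an idea of Strang \cite{S64} and compare the scheme with a smooth family that solves it to very high order. Since $L^1$ transport need not preserve Riemannian metrics, this family consists of Finsler metrics. Second, at every step we move each data point to the barycenter of its walk. This happens only in the proof, and plays the role of DeTurck's trick \cite{D83}. The motion disturbs the density of the sample, and we control that effect by using the normalization of Coifman and Lafon \cite{CL} at a much finer scale than that of the walks. Third, the error that is left on an edge is too large to be summed over a path, but its main part is a difference of two endpoint terms, which cancel along geodesics.

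\subsection{Computational issues}
A step requires one shortest path computation and one linear program per edge, so the total cost is polynomial in $n$. Our exponents have not been optimized and are far from practical. The theorem concerns the discrete-time flow with the walks of Definition \ref{flowdef}. We make no claim about nearest-neighbor walks, or about times beyond the first singularity.

\subsection{Organization of the paper}
Section \ref{background} defines the flow and states the results. Section \ref{previous} lists the known facts that we use. Section \ref{finsler} constructs the Finsler metrics. Section \ref{stability} proves stability, which gives the deterministic Theorem \ref{deterministic}. Random samples are treated in Section \ref{random}.

\section{Background and Definitions}\label{background}

\subsection{Coarse Ricci curvature}
For a pseudometric $\varrho$ and probability measures $m,m'$, let
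\[
W^\varrho(m,m')=\min_\Pi\int\varrho\,d\Pi ,
\]
where $\Pi$ ranges over couplings of $m$ and $m'$. This is again a pseudometric. By Kantorovich duality it depends only on $m-m'$, so one may instead minimize over plans from $(m-m')_+$ to $(m'-m)_+$. Given a random walk $x\mapsto m_x$, Ollivier's curvature is
\[
\kappa(x,y)=1-\frac{W^\varrho(m_x,m_y)}{\varrho(x,y)},\qquad \varrho(x,y)>0 .
\]
We write $W_2$ for the quadratic transportation distance, which appears only in proofs.

\subsection{Sample version of the Ricci flow}
Fix a smooth function $k:[0,\infty)\to(0,\infty)$ that is constant near $0$ and equals $e^{-s^2/4}$ for large $s$. Set
\[
G(u)=\frac{k(|u|)}{\int_{\R^d}k(|u'|)\,du'},\qquad
\varsigma=\frac1{2d}\int_{\R^d}|u|^2G(u)\,du .
\]
Given $h>0$, put
\[
\eps=\sqrt h,\qquad r=h^6,\qquad t_j=j\varsigma h .
\]

\begin{definition}[Ollivier--Ricci flow]\label{flowdef}
Let $X\subset\R^N$ have $n$ points. Join $x$ and $y$ by an edge if $\|x-y\|\le r$, and suppose that this graph is connected. Let $w_0(x,y)=\|x-y\|$. Given edge lengths $w_j$, let $\varrho_j$ be the shortest path pseudometric and define
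\begin{align*}
\hat\theta_j(z)&=\frac1n\sum_{z'\in X}k\big(\varrho_j(z,z')/h\big),\\
m^j_x(z)&=\frac1{Z^j_x}\,\frac{k\big(\varrho_j(x,z)/\eps\big)}{\hat\theta_j(z)},\\
w_{j+1}(x,y)&=W^{\varrho_j}(m^j_x,m^j_y),
\end{align*}
where $Z^j_x$ makes $m_x^j$ a probability measure on $X$.
\end{definition}

Each $w_j$ is the restriction to the edges of a pseudometric on $X$. Hence $\varrho_j=w_j$ on edges, and $w_{j+1}=(1-\kappa_j)w_j$, where $\kappa_j$ is the curvature of $(X,\varrho_j,m^j)$.

\begin{remark}
The following formal computation explains the two bandwidths; it is not used in the proofs. In flat space, take a Gaussian $k$ and estimate the density at bandwidth $b$. A step then multiplies a longitudinal displacement of the sample with frequency $\xi$ by
\[
1+2h|\xi|^2e^{-h|\xi|^2}\big(1-e^{-b^2|\xi|^2}\big).
\]
This is $1+O(h)$ uniformly in $\xi$ only if $b=O(h)$. The customary choice $b=\sqrt h$ makes the points clump.
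\end{remark}

\subsection{Statement of results}\label{results}
Throughout, $\Sigma^d\subset\R^N$ is a smooth closed connected submanifold with $d\ge2$, induced metric $g_0$ and second fundamental form $\mathrm{II}$. The probability measure $\mu$ has a smooth positive density on $\Sigma$, and $g(t)$, $0\le t\le T$, is a smooth solution of \eqref{RF} with $g(0)=g_0$. The distance of a Riemannian or Finsler metric $F$ is written $\dd_F$. Constants $C$ depend only on $\Sigma,\mu,k$ and $T$.

\begin{thmx}[Approximation of the Ricci flow]\label{main}
Let $X_n=\{\xi_1,\dots,\xi_n\}$ be an i.i.d.\ sample from $\mu$. Let $\sigma>0$, and let $h=h_n\to0$ with
\[
h_n\ge n^{-\frac1{16d+\sigma}} .
\]
Almost surely, for all large $n$ the graph is connected and the following hold whenever $t_j\le T$.
\begin{enumerate}
\item[(a)] For all $x,y\in X_n$,
\[
\big|\varrho_j(x,y)-\dd_{g(t_j)}(x,y)\big|\le C\big(h\,\dd_{g(t_j)}(x,y)+r^2\big).
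\]
\item[(b)] For every edge with $\|x-y\|\ge r^2$, if $v$ is the projection of $y-x$ to $T_x\Sigma$, then
\[
\left|\frac{\kappa_j(x,y)}{\varsigma h}-\frac{\Ric_{g(t_j)}(v,v)}{|v|^2_{g(t_j)}}\right|\le Ch .
\]
\end{enumerate}
\end{thmx}

By Nash's embedding theorem, every closed connected Riemannian manifold of dimension at least two occurs as $(\Sigma,g_0)$. Theorem \ref{main} follows from a statement with no randomness. Let $\mu_n$ be the uniform probability measure on $X$.

\begin{thmx}\label{deterministic}
There is $h_0>0$ with the following property. Let $h\le h_0$ and let $X\subset\Sigma$ be finite. Suppose that a Borel map $\pi:\Sigma\to X$ satisfies
\begin{equation}\label{matching}
\pi_*\mu=\mu_n,\qquad \sup_z\|\pi(z)-z\|\le h^{16}.
\end{equation}
Then the graph on $X$ is connected, and (a) and (b) hold.
\end{thmx}

In particular, the sample determines when the flow becomes singular.

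\begin{corx}\label{singular}
Suppose that the Ricci flow of $g_0$ has maximal time $T_*<\infty$. In the setting of Theorem \ref{main}, let $\hat T_n(M)$ be the first $t_j$ at which $|\kappa_j|>M\varsigma h$ on some edge with $\|x-y\|\ge r^2$. Then almost surely
\[
\lim_{M\to\infty}\limsup_{n\to\infty}|\hat T_n(M)-T_*|=0 .
\]
\end{corx}

\subsection{Notation and table of definitions}
A quantity is \emph{negligible} if it is $O(\eps^{100})$, and is $O(\eps^\infty)$ if it is $O(\eps^m)$ for every $m$. We put $L=\log(1/\eps)$, so that $e^{-cL^2}=O(\eps^\infty)$ for $c>0$. Given a metric $g$, the \emph{$u$-coordinates at $p$} are defined by $z=\exp_p(\eps u)$. A function $R(u)$ is \emph{tame} if $|\nabla^iR|\le C(1+|u|)^C$ for $i\le3$ and $|u|\le4L$.

\begin{center}
\begin{tabular}{|l|l|l|}\hline
Notation&Description&Where found\\\hline\hline
$\eps$&range of the walks&Definition \ref{flowdef}\\
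$h=\eps^2$&bandwidth for the density&Definition \ref{flowdef}\\
$r=\eps^{12}$&connection radius&Definition \ref{flowdef}\\
$\delta=\eps^{65/2}$&accuracy of the comparison&Definition \ref{close}\\
$\theta,\ \gamma_p$&continuum density and walks&Section \ref{kernels}\\
$F_t$&approximating Finsler metrics&Proposition \ref{approx}\\
$\iota$&moving positions of the points&Definition \ref{close}\\\hline
\end{tabular}
\end{center}

\section{Summary of previous results}\label{previous}

\begin{theorem}[{\cite[Theorem 2]{GGHS}}]\label{infty}
With probability at least $1-Cn^{-2}$, there is a Borel map $\pi:\Sigma\to X_n$ with $\pi_*\mu=\mu_n$ and $\sup_z\|\pi(z)-z\|\le C(\log n)^{3/4}n^{-1/d}$.
\end{theorem}

\begin{proposition}\label{poincare}
Let $\gamma$ be a probability measure on a Euclidean ball, or on the whole space, whose density is within a factor $C$ of a multiple of $e^{-|u|^2/4}$. Then $\gamma$ satisfies a Poincar\'e inequality with constant depending only on $C$. Moreover $W_2((1+\psi)\gamma,\gamma)\le C'\|\psi\|_{L^2(\gamma)}$ for every probability measure $(1+\psi)\gamma$.
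\end{proposition}

The first assertion follows by comparison with the Gaussian Poincar\'e inequality on convex sets. The second follows from it and from the inequality $W_2(\gamma',\gamma)\le2\|\gamma'-\gamma\|_{\dot H^{-1}(\gamma)}$ of \cite{P18}.

\begin{proposition}\label{parabolic}
On a closed manifold, let $\mathcal P_t=\sum_iX_i^2+X_0+c+\mathcal K_t$. Assume that the vector fields $X_i$ and the function $c$ are smooth in space and time, and that $\mathcal K_t$ is a smooth family of bounded operators on every $C^m$. Then $\partial_tf=\mathcal P_tf+S$ has a smooth solution on $[0,T]$ for all smooth $S$ and $f(0)$.
\end{proposition}

No ellipticity is assumed here. For $\mathcal K=0$, the Feynman--Kac formula and the smoothness of stochastic flows \cite{K90} give a propagator that is bounded on every $C^m$. The Duhamel series in $\mathcal K$ then converges in every $C^m$.

All our Finsler metrics are reversible, strongly convex and smooth off the zero section.

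\begin{lemma}\label{polar}
In a chart, $\dd_F(y,y+s\xi)/|s|$ extends to a smooth function of $(y,\xi,s)$ for $\xi\ne0$ and $s$ near $0$. It equals $F(y,\xi)$ at $s=0$, and depends smoothly on parameters in $F$.
\end{lemma}

\begin{proof}
The geodesic with initial velocity $\eta\ne0$ has the form $y+sE(y,\eta,s)$, with $E$ smooth and $E(y,\eta,0)=\eta$. Solve $E=\xi$ for $\eta$. The distance is then $|s|F(y,\eta)$.
\end{proof}

Thus the Hessian of $\dd_F$ is $O(1/\dd_F)$ near the diagonal. Given an auxiliary Riemannian metric $g$, we write nearby points as
\begin{equation}\label{midpoint}
p=\exp_x(-sv/2),\qquad q=\exp_x(sv/2),\qquad |v|_g=1,\quad s>0 .
\end{equation}
The lemma and the symmetry of $\dd_F$ give
\begin{equation}\label{Bdef}
\dd_F(p,q)=s\big(F(x,v)+s^2B[F](x,v)+O(s^4)\big),
\end{equation}
where $B[F]$ is a smooth function of a finite jet of $F$.

\section{Transport between Finsler Kernels. The Approximate Flow}\label{finsler}

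\subsection{Continuum walks}\label{kernels}
Fix a Riemannian metric $g$ and a smooth function $f$ on the projectivized tangent bundle $P\Sigma$. For small $\tau$ let $F=e^{\tau f}|\cdot|_g$. We will eventually take $\tau=h$. With a fixed symmetric cutoff $\chi$ equal to $1$ near the diagonal, put
\[
\kk(z,z')=h^{-d}\chi(z,z')\,k\big(\dd_F(z,z')/h\big),\qquad
\theta(z)=\int\kk(z,z')\,d\mu(z').
\]
The kernel $\kk$ is smooth because $k$ is constant near $0$. The substitution $z'=z+h\xi$ and Lemma \ref{polar} show that $\theta$ is positive, smooth in $(z,h,\tau)$ across $h=0$, and even in $h$. For $\tau=0$, the measure $\mu/\theta$ is a constant multiple of $\mathrm{vol}_g$ up to $O(h^2)$.

Let $\gamma_p$ be the probability measure proportional to
\[
k\big(\dd_F(p,z)/\eps\big)\,\frac{d\mu(z)}{\theta(z)}
\]
on the $g$-ball of radius $L\eps$ about $p$.

We first work with formal power series, always with $h=\eps^2$. Let $\OO$ be the class of smooth functions of $u$ all of whose derivatives have polynomial growth. In $u$-coordinates at $x$, expand the density of $\gamma_{\exp_x(\eps b)}$ in $(\eps,\tau,b)$, ignoring the restriction to a ball. By Lemma \ref{polar} this gives a series $\Gamma(b,u)$ with coefficients in $G\OO$ and $\int\Gamma\,du=1$. Expand also the norm $\xi\mapsto F(\exp_x(\eps u),(d\exp_x)_{\eps u}\xi)$ and its dual norm $F^*(u,\eta)$. As the coordinates are normal,
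\begin{equation}\label{flat}
\Gamma(b,u)=G(u-b)+O(\eps^2),\qquad F^*(u,\eta)=|\eta|+O(\eps^2)\qquad\text{if }\tau=0 .
\end{equation}
Write $\nabla^F\varphi=\partial_\eta F^*(u,d\varphi)$. This is the $F$-unit vector on which $d\varphi$ takes the value $F^*(u,d\varphi)$.

\subsection{The Monge--Kantorovich equations}
We solve formally the equations for $L^1$ transport \cite{EG} from $\gamma_p$ to $\gamma_q$, where $p,q$ are as in \eqref{midpoint} and $s=\eps\lambda$. Divergences are Euclidean.

\begin{lemma}\label{formal}
There is a unique pair of formal series $\varphi=\langle v,u\rangle+\cdots$ and $\omega=G+\cdots$ in $(\eps,\tau,\lambda)$, with coefficients in $\OO$ and $G\OO$ respectively, such that $\varphi(0)=0$ and
\begin{equation}\label{MK}
F^*(u,d\varphi)=1,\qquad
-\dv(\omega\nabla^F\varphi)=\varpi:=\frac{\Gamma(\lambda v/2,u)-\Gamma(-\lambda v/2,u)}\lambda .
\end{equation}
The series
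\[
A(x,v)=\int\omega\,du=\int\varphi\,\varpi\,du
\]
is even in each of $v,\eps,\lambda$, and equals $F(x,v)$ when $\eps=0$. If $\tau=0$ then $\varphi=\langle v,u\rangle+O(\eps^2)$, and if also $\lambda=0$ then $\omega=G+O(\eps^2)$.
\end{lemma}

\begin{proof}
Write $u=(u_1,u')$ with $u_1=\langle v,u\rangle$, and argue by induction on the total degree. The coefficients of a given monomial must satisfy
\[
\partial_1\varphi_I=R_I,\qquad \partial_1\omega_I+\dv'(G\nabla'\varphi_I)=GR_I',
\]
where $R_I,R_I'\in\OO$ are already known. We have $\int GR_I'=0$, because $GR'_I$ is made of divergences and a coefficient of $\varpi$.

The first equation determines $\varphi_I$ up to adding a function $\zeta(u')$. The second has a solution $\omega_I\in G\OO$, necessarily unique, exactly when $GR_I'-\dv'(G\nabla'\varphi_I)$ has integral zero on every line parallel to $v$. To see the decay, integrate from $-\infty$ when $u_1<0$ and from $+\infty$ when $u_1>0$. With $G_\perp=\int G\,du_1$, the condition becomes
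\[
\dv'(G_\perp\nabla'\zeta)=G_\perp R,\qquad\text{where } R\in\OO,\quad\int G_\perp R=0 .
\]
Outside a compact set, $G_\perp$ is a multiple of $e^{-|u'|^2/4}$. By Proposition \ref{poincare} there is a solution in $H^1(G_\perp)$, unique up to a constant, and it is smooth by elliptic regularity. It satisfies $\Delta\zeta-\frac12u'\cdot\nabla\zeta=\tilde R$, where $\tilde R-R$ has compact support. Mehler's formula gives
\[
\nabla\zeta(u')=-\int_0^\infty e^{-t/2}\,\mathbb E\,\nabla\tilde R\big(e^{-t/2}u'+\sqrt{1-e^{-t}}\,Z\big)\,dt,\qquad Z\sim N(0,2I),
\]
so $\zeta\in\OO$. This proves existence and uniqueness. The two formulas for $A$ agree by integration by parts.

The other assertions follow from uniqueness. The problem is invariant under $\lambda\mapsto-\lambda$, under $(v,\varphi)\mapsto(-v,-\varphi)$, and under $(\eps,u,v)\mapsto(-\eps,-u,-v)$. When $\eps=0$ it is translation invariant, and is solved by the linear function $\varphi=\partial_\xi F(x,v)\cdot u$ and by $\omega=F(x,v)\int_{-1/2}^{1/2}\Gamma(0,u-t\lambda v)\,dt$. The last assertion comes from \eqref{flat}.
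\end{proof}

Each stage of this construction is linear and preserves polynomial bounds. The coefficients therefore depend smoothly on $(x,v)$ and on any parameters in $g$ and $f$. The coefficient of $\tau^i$ is a homogeneous polynomial of degree $i$ in $f$.

Let $A_0=A|_{\lambda=0}$, extended to be $1$-homogeneous in $v$. Since \eqref{MK} is invariant under changes of coordinates, uniqueness shows that $A_0$ depends on $F$ and $\mu$ but not on the auxiliary metric $g$. For a vector field $Y$ put
\[
f_Y(x,v)=\langle\nabla_vY,v\rangle_g/|v|_g^2 .
\]

\begin{lemma}\label{linearization}
For $|v|_g=1$,
\begin{equation}\label{A0}
\log\frac{A_0}F=h\big(-\varsigma\Ric_g(v,v)+\tau\mathcal Lf+O(\tau^2)\big)+O(h^2).
\end{equation}
Here $\mathcal Lf=\mathcal Pf+f_{V[f]}$, where $\mathcal P$ is an operator on $P\Sigma$ of the type in Proposition \ref{parabolic}, and $V[f]$ is a smooth vector field on $\Sigma$ depending linearly on $f$.
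\end{lemma}

\begin{proof}
Put $\lambda=0$. For a smooth function $E$ let $ME(p)=\int E\,d\gamma_p$. Since $\Gamma(0,u)$ is even in $u$ when $\eps=0$,
\[
ME=E+h\,(V\cdot\nabla E+Q:\nabla^2E)+O(\eps^3).
\]
The vector field $V$ and the tensor $Q$ depend on $\tau$, and $2Q(p)$ is the covariance of the density proportional to $k(F(p,\cdot))$. At $\tau=0$ we have $V=0$, $Q=\varsigma g^{-1}$ and $\varphi=\langle v,u\rangle+h\varphi_2+O(\eps^3)$. Note also that
\begin{equation}\label{pairing}
\int\eps^{-1}E(\exp_x(\eps u))\,\varpi\,du=\partial_v(ME)(x).
\end{equation}

Let $\tau=0$, and let $E$ be the signed distance to $\exp_x(v^\perp)$ near $x$. Then $|\nabla E|=1$ and $\nabla^2E(x)=0$. By the eikonal equation, the coefficient of $h$ in $\eps^{-1}E(\exp_x(\eps u))$ differs from $\varphi_2$ by a function of $u'$. Such a function integrates to zero against $\varpi|_{\eps=0}=-\partial_1G$. Hence $A_0=1+\varsigma h\,\partial_v\Delta E+O(\eps^3)$, and Bochner's formula gives $\partial_v\Delta E(x)=-\Ric(v,v)$.

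Let a dot denote $\partial_\tau$ at $\tau=0$. Differentiating the eikonal equation gives $d\dot\varphi(\nabla^F\varphi)=f(\exp_x(\eps u),\nabla^F\varphi)$. Therefore
\[
\dot A_0=\int f(\exp_x(\eps u),\nabla^F\varphi)\,\omega\,du+\int\varphi\,\dot\varpi\,du .
\]
In the first integral, $\nabla^F\varphi=v+O(h)$ and $\omega=G+O(h)$. By Taylor's formula this integral equals
\[
f(x,v)+h\Big(\varsigma\sum_i\partial_{x^i}^2f+X_0f+cf\Big)+O(\eps^3),
\]
where $x^i$ are normal coordinates and $X_0,c$ do not depend on $f$. The second order part has the symbol of a horizontal Laplacian on $P\Sigma$. By a partition of unity it is a sum of squares of vector fields, up to lower order terms.

In the second integral, $h\varphi_2$ contributes $h\int\partial_1\varphi_2\,\dot\Gamma(0,u)|_{\eps=0}\,du+O(\eps^3)$. The term $\langle v,u\rangle$ is handled by \eqref{pairing} with $E=\langle v,\exp_x^{-1}(\cdot)\rangle$. Again $\nabla^2E(x)=0$, so it contributes
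\[
h\big(\langle\nabla_v\dot V,v\rangle+\dot Q:\nabla_v\nabla^2E\big)+O(\eps^3).
\]
The $\varphi_2$ term and the $\dot Q$ term are integrals of $f(x,\cdot)$ over the fiber against smooth kernels, so they are bounded on every $C^m$. Take $V[f]=\dot V$. Passing from $\dot A_0$ to $\dot A_0/A_0-f$ removes the term $f(x,v)$ and changes only $c$ at order $h$.
\end{proof}

\subsection{Construction of the approximate flow}
From now on $\tau=h$. By Lemma \ref{formal}, $A-A_0$ is divisible by $\eps^2\lambda^2=s^2$, so
\begin{equation}\label{Aexp}
A=A_0+s^2A_1+O(s^4/h),
\end{equation}
where $A_0$ and $A_1$ are formal series in $h$. For $|v|_g=1$ define
\begin{equation}\label{Rdef}
c=B[A_0]-A_1,\qquad \mathcal R_g(F)=A_0-c\,r^2/|v|_{g_0}^2 .
\end{equation}
These are series in $h$, since $r=h^6$. The quantity $c$ measures the saving from crossing a distance in one step instead of many. Thus $\mathcal R_g(F)$ is the metric seen by paths that use the longest available edges.

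\begin{proposition}\label{approx}
There is a smooth function $f(t,h)$ on $P\Sigma$, smooth also in $(t,h)\in[0,T]\times[0,1]$, such that $F_t=e^{hf(t,h)}|\cdot|_{g(t)}$ satisfies
\[
F_{t+\varsigma h}=\mathcal R_{g(t)}(F_t),\qquad
F_0(x,v)=1-\frac{r^2}{24}|\mathrm{II}(v,v)|^2\quad\text{for }|v|_{g_0}=1,
\]
as identities of Taylor series in $h$.
\end{proposition}

\begin{proof}
Take logarithms and insert $f=\sum_{i\ge0}h^if_i(t)$. By \eqref{A0}, the equation at order $h$ is \eqref{RF}. At order $h^{i+2}$ it is
\begin{equation}\label{corrector}
\varsigma\partial_tf_i=\mathcal Lf_i+S_i,
\end{equation}
where $S_i$ is smooth and determined by $g,f_0,\dots,f_{i-1}$. The initial value $f_i(0)$ is prescribed.

The function $f_Y$ is the first variation of $\log|v|_g$ under pullback by the flow of $Y$. Pullbacks are Riemannian metrics, so by \eqref{A0}, $\mathcal Lf_Y$ is the corresponding variation of $-\varsigma\Ric(v,v)/|v|^2$. The pullback of a Ricci flow by a fixed diffeomorphism is a Ricci flow. Hence, for a time-dependent $Y$,
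\[
(\varsigma\partial_t-\mathcal L)f_Y=\varsigma f_{\partial_tY}.
\]
Use Proposition \ref{parabolic} to solve $\varsigma\partial_t\tilde f=\mathcal P\tilde f+S_i$ with the prescribed initial value. Let $Y(t)=\varsigma^{-1}\int_0^tV[\tilde f]\,dt'$. Then $f_i=\tilde f+f_Y$ solves \eqref{corrector} on all of $[0,T]$. Borel's lemma provides a smooth $f$ with these Taylor coefficients.
\end{proof}

\subsection{Estimates for the transportation distance}
Fix $t$ with $t+\varsigma h\le T$. Use $g=g(t)$ and $F=F_t$ to define $\gamma_p$, and put $\dd=\dd_{F_t}$ and $\dd^+=\dd_{F_{t+\varsigma h}}$. For nearby $p\ne q$, let $v_p$ and $v_q$ be the $g$-unit tangents, at its two ends, of the $\dd^+$-geodesic from $p$ to $q$.

\begin{proposition}\label{transport}
For small $h$ there are functions $\varphi_{p,v}(u)=\langle v,u\rangle+hR_{p,v}(u)$, with $R_{p,v}$ and $\partial_vR_{p,v}$ tame, for which the following holds. If $0<\|p-q\|\le r+3r^2$ and $s=\dd_g(p,q)$, there is a function $\Psi$ with these properties.
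\begin{enumerate}
\item[(a)] In $u$-coordinates at $p$, the function $\Psi-\eps\varphi_{p,v_p}$ is a constant plus $hs$ times a tame function. The same holds at $q$, with $\varphi_{q,v_q}$.
\item[(b)] The number $I(p,q)=\int\Psi\,d(\gamma_q-\gamma_p)$ satisfies
\begin{equation}\label{consistent}
-Cr^4\le I(p,q)-\dd^+(p,q)\le Cr^2\Big(\big|r-\|p-q\|\big|+r^2\Big).
\end{equation}
\item[(c)] Let $\nu,\nu'$ be probability measures on the ball of radius $3L\eps$ about $p$, with $W_2(\nu,\gamma_p)\le e$ and $W_2(\nu',\gamma_q)\le e$. Up to negligible errors,
\[
0\le W^{\dd}(\nu,\nu')-\int\Psi\,d(\nu'-\nu)\le Ce^2/s .
\]
\end{enumerate}
Moreover, \eqref{consistent} holds with $\|p-q\|$ in place of $I(p,q)$ and $\dd_{F_0}$ in place of $\dd^+$.
\end{proposition}

\begin{proof}
The construction applies to every pair \eqref{midpoint} with $s\le Cr$. Truncate the series of Lemma \ref{formal} at a large fixed order, and evaluate at $\tau=h$ and $\lambda=s/\eps$. On $|u|\le10L$, the first equation in \eqref{MK} holds up to a negligible error. The second holds for the actual densities, without their restriction to balls, up to $G$ times a negligible error. In this region $\omega=(1+o(1))G$. Put $\Psi(\exp_x(\eps u))=\eps\varphi(u)$, and let $\varphi_{x,v}$ be the truncation at $\lambda=0$. Then $I(p,q)=sA$ up to a negligible error.

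\emph{Proof of (a).} We have $\varphi=\langle v,u\rangle+hR$, where $R$ and all its derivatives in $(u,x,v,\lambda)$ are polynomially bounded in $u$. Identify tangent spaces by parallel transport. For $|b|\le1$, the $u$-coordinates at $x$ and the coordinates $\bar u$ at $\exp_x(\eps b)$ are related by
\begin{equation}\label{change}
u=\bar u+b+h|b|\cdot(\text{a tame function}).
\end{equation}
Indeed, before rescaling, the correction vanishes for $b=0$ and is of third order at the origin. Geodesics of $F_{t+\varsigma h}$ have $g$-curvature $O(h)$, so $v_p$ and $v_q$ equal $v+O(hs)$. Apply \eqref{change} with $b=\mp\lambda v/2$. Replacing $(x,v,\lambda)$ by $(p,v_p,0)$ or $(q,v_q,0)$ changes $R$ by $\lambda$ times a tame function. Since $\eps h\lambda=hs$, this gives (a).

\emph{Proof of (c).} Let $D(z,z')=\dd(z,z')-\Psi(z')+\Psi(z)$ on the ball of radius $4L\eps$ about $x$. By the eikonal equation, $D\ge0$ up to a negligible error. This gives the lower bound.

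For the upper bound, let $\Gamma_a$, $0\le a\le1$, interpolate linearly between the two densities. The velocity field
\[
\lambda\omega\nabla^F\varphi/\Gamma_a=\lambda(v+o(1))
\]
satisfies the continuity equation for $\Gamma_a$, up to $\Gamma_a$ times a negligible error. Its time-one map therefore carries $\gamma_p$ to $\gamma_q$ up to negligible total variation. Along its trajectories, $\Psi$ increases by the $F$-length up to a negligible error. We obtain a coupling $(Z,Z')$ of $\gamma_p$ and $\gamma_q$ such that, outside an event of negligible probability, $D(Z,Z')$ is negligible and $\dd_g(Z,Z')\ge s/2$.

Let $P$ be such a pair and $\xi$ an increment of it in normal coordinates. If $|\xi|\le s/8$, the bound $C/s$ for the Hessian of $D$ gives
\[
D(P+\xi)+D(P-\xi)\le2D(P)+C|\xi|^2/s .
\]
Thus $D(P+\xi)\le C|\xi|^2/s$ up to a negligible error. The same bound holds for $|\xi|\ge s/8$ because $D$ is Lipschitz. Glue $(Z,Z')$ to $W_2$-optimal couplings with $\nu$ and $\nu'$, and integrate $D$.

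\emph{Proof of (b).} For small $h$, the truncation of $A_0$ is a Finsler metric. By (c) with $e=0$, \eqref{Bdef} and \eqref{Aexp},
\[
W^{\dd}(\gamma_p,\gamma_q)=\dd_{A_0}(p,q)-c(x,v)s^3+O(r^4).
\]
Take $s=r$ and apply the triangle inequality for $W^\dd$ at the $A_0$-midpoint of $p$ and $q$. Since $c$ is bounded in $C^1$, we get $-cr^3\le-2c(r/2)^3+O(r^4)$. Hence
\begin{equation}\label{csign}
-Cr\le c\le C .
\end{equation}
For a general pair, \eqref{Bdef}, \eqref{Rdef} and Proposition \ref{approx} give
\[
I(p,q)-\dd^+(p,q)=sc\big(r^2/|v|^2_{g_0}-s^2\big)+O(r^4)
=\frac{sc}{|v|_{g_0}^2}\big(r^2-\|p-q\|^2\big)+O(r^4).
\]
Together with \eqref{csign}, this proves \eqref{consistent}.

Finally, for $g=g_0$ we have $\|p-q\|=s-s^3|\mathrm{II}(v,v)|^2/24+O(s^4)$. The same computation, with $A_0=|\cdot|_{g_0}$ and $c=|\mathrm{II}(v,v)|^2/24$, proves the last assertion.
\end{proof}

\section{Stability and Convergence. Proof of Theorem \ref{deterministic}}\label{stability}

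Assume \eqref{matching}. Call $x,y\in X$ \emph{separated} if $\|x-y\|\ge r^2$. Let $\delta=\eps^{65/2}$, and let $K\ge1$ be a constant to be fixed at the end of the section. Comparing exponents, we find
\begin{equation}\label{scales}
\begin{gathered}
\frac{Lr^4}\eps+\frac{(\eps^3\delta)^2}{r^2}+\frac{(\delta/h)^2}r=o(h\delta r),\\
r^3+\frac{(\delta/h)^2}{r^2}=o(\eps^3\delta),\qquad \frac\delta\eps=o(h^2r^2).
\end{gathered}
\end{equation}

\begin{definition}\label{close}
Let $\Lambda\ge1$. A pseudometric $\varrho$ on $X$ is \emph{$\Lambda$-close to $F_t$} if there is a map $\iota:X\to\Sigma$ such that $\|\iota x-x\|\le\Lambda\delta/\eps$ for all $x$, and
\begin{equation}\label{closeeq}
|\varrho(x,y)-\dd_{F_t}(\iota x,\iota y)|\le\Lambda\delta\big(\dd_{F_t}(\iota x,\iota y)+K\eps^3\big)
\end{equation}
for all separated $x,y$.
\end{definition}

\begin{convention}
Until $K$ is fixed, constants $C$ and the symbol $O(\cdot)$ do not depend on $\Lambda$ or $K$. The required smallness of $h$, and the symbol $o(\cdot)$, may depend on upper bounds for $\Lambda$ and $K$.
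\end{convention}

If $x,y$ are not separated, some point of $X$ within $3r^2$ of $x$ is separated from both. So closeness implies
\begin{equation}\label{tiny}
\varrho(x,y)+\dd_{F_t}(\iota x,\iota y)\le Cr^2\qquad\text{if }\|x-y\|<r^2 .
\end{equation}

In the next three subsections, $\varrho$ is $\Lambda$-close to $F_t$, and $\hat\theta$ and $m_x$ are built from $\varrho$. The symbols $g,\dd,\dd^+,\kk,\theta,\gamma_p$ refer to time $t$, as in Proposition \ref{transport}.

\subsection{The density normalization}
Put $J=\iota\circ\pi$ and $\Delta=\Lambda\delta/\eps$. The map $J$ moves points by at most $C\Delta$. Let
\[
\tilde\mu=J_*\mu=\iota_*\mu_n,\qquad\tilde\theta(z)=\int\kk(z,z')\,d\tilde\mu(z').
\]
Derivatives of $\kk$ of order $i$ are bounded by $Ch^{-d-i}e^{-\dd(z,z')/h}$. Therefore
\begin{equation}\label{thetatilde}
|\tilde\theta-\theta|\le C\Delta/h,\qquad|\nabla(\tilde\theta-\theta)|\le C\Delta/h^2 .
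\end{equation}

Moving points by $\Delta$ can change an average at scale $\eps$ by $\Delta/\eps$. The next lemma shows that the normalization gains a factor $h$.

\begin{lemma}\label{normalization}
Let $E(z)=\eps^{-d}e^{-\dd(p,z)/\eps}$. If $|\nabla^i\Phi|\le C\eps^{-i}E$ for $i\le3$, then
\[
\left|\int\frac\Phi{\tilde\theta}\,d\tilde\mu-\int\frac\Phi\theta\,d\mu\right|\le C\eps\Delta=C\Lambda\delta .
\]
\end{lemma}

\begin{proof}
Let $\mu'=\tilde\mu-\mu$ and $\psi=\Phi/\theta^2$. If $|\nabla U|\le E$, then $|\int U\,d\mu'|\le C\Delta$. Expanding $1/\tilde\theta$ and using \eqref{thetatilde}, we write the difference as
\[
\int\psi\theta\,d\mu'-\int\psi(\tilde\theta-\theta)\,d\mu-\int\psi(\tilde\theta-\theta)\,d\mu'+O(\Delta^2/h^2).
\]
The third integral is $O(\Delta^2/h^2)$ by \eqref{thetatilde}, and $\Delta^2/h^2=o(\eps\Delta)$. Since $\kk$ is symmetric, the first two terms combine to $\int U\,d\mu'$, where
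\[
U(z)=\int\kk(z,z')\big(\psi(z)-\psi(z')\big)\,d\mu(z').
\]
In a chart, $U(z)=\int a(z,\xi,h)(\psi(z)-\psi(z+h\xi))\,d\xi$. The function $a$ is smooth, it has Gaussian decay in $\xi$ together with its derivatives, and it is even in $\xi$ at $h=0$. So the first moments of $a$ and $\partial_za$ are $O(h)$. Differentiate in $z$ and expand $\psi$ and $\nabla\psi$ to second order. This gives $|\nabla U|\le Ch^2\eps^{-3}E=C\eps E$, and the lemma follows.
\end{proof}

\subsection{Recentering the walks}
Let $\nu_x$ be the normalized restriction of $\iota_*m_x$ to the ball of radius $2L\eps$ about $\iota x$.

\begin{lemma}\label{walks}
The total variation of $\nu_x-\iota_*m_x$ is $O(\eps^\infty)$. There is a point $p=\iota^+x$, within $C\Lambda\eps\delta$ of $\iota x$, such that in $u$-coordinates at $p$:
\begin{enumerate}
\item[(a)] $W_2(\nu_x,\gamma_p)\le C\Lambda\delta/h$, the distance being measured in $(\Sigma,g)$;
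\item[(b)] $|\int R\,d(\nu_x-\gamma_p)|\le C\Lambda\delta$ for every tame $R$;
\item[(c)] $|\int u\,d(\nu_x-\gamma_p)|\le C\Lambda h\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (a) and (b) for every $p$ within a fixed multiple of $\Lambda\eps\delta$ of $\iota x$. Note that $|(\log k)'(s)|\le Cs$, and that $K\eps^3\le h$ for small $h$. By \eqref{closeeq}, writing $\ell=\dd(\iota z,\iota z')$,
\[
k(\varrho(z,z')/h)=k(\ell/h)\big(1+O(\Lambda\delta(1+\ell^2/h^2))\big)\qquad\text{if }\ell\le Lh .
\]
For pairs that are not separated, the two values of $k$ are equal by \eqref{tiny}. If $\ell\ge Lh$, then $\varrho\ge\ell/2$ and both values are $O(\eps^\infty)$. Summing over $z'$, we obtain
\begin{equation}\label{hattheta}
h^{-d}\hat\theta(z)=\tilde\theta(\iota z)\big(1+O(\Lambda\delta)\big).
\end{equation}
In the same way, if $u$ is the coordinate of $\iota z$ and $|u|\le4L$, then
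\begin{equation}\label{hatk}
k(\varrho(x,z)/\eps)=k(\dd(p,\iota z)/\eps)\big(1+O(\Lambda\delta(1+|u|^2))\big).
\end{equation}
The points with $\dd(p,\iota z)\ge L\eps/2$ carry $m_x$-mass $O(\eps^\infty)$. This proves the first assertion.

Lift $m_x$ to the probability measure on $\Sigma$ proportional to $k(\varrho(x,\pi z)/\eps)\,d\mu(z)/\hat\theta(\pi z)$. Its image under $J$ is $\iota_*m_x$. By \eqref{thetatilde}, \eqref{hattheta} and \eqref{hatk}, its normalized restriction to the ball of radius $L\eps$ about $p$ has density $1+O(\Delta/h)$ with respect to $\gamma_p$. Proposition \ref{poincare}, applied in $u$-coordinates, gives $W_2(\nu_x,\gamma_p)\le C\eps\Delta/h+C\Delta$. This is (a).

For (b), let $\Phi=\eps^{-d}R(u)k(\dd(p,\cdot)/\eps)$, cut off smoothly between $|u|=3L$ and $|u|=4L$. Let $\Phi_1$ be the same function with $R=1$. By \eqref{hattheta} and \eqref{hatk},
\[
\int R\,d\nu_x=\frac{\int\Phi/\tilde\theta\,d\tilde\mu}{\int\Phi_1/\tilde\theta\,d\tilde\mu}+O(\Lambda\delta).
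\]
The denominator is bounded below. Apply Lemma \ref{normalization} to both integrals.

It remains to choose $p$. Let $b=\int u\,d(\nu_x-\gamma_{\iota x})$, computed at $\iota x$. Then $|b|\le C\Lambda\delta$ by (b). Put $p=\exp_{\iota x}(\eps b)$. When the center moves from $\iota x$ to $p$, the integral $\int u\,d\nu_x$ changes by $-b+O(h|b|)$, by \eqref{change} and (b). Up to a negligible error, $\int u\,d\gamma_p$ is $h$ times a vector field in $p$ that is bounded in $C^1$, by \eqref{flat} and $\tau=h$. So it changes by $O(h\eps|b|)$ plus a negligible error. This proves (c).
\end{proof}

\subsection{The new edge lengths}
For a $g$-unit vector $v$ at $p=\iota^+x$, define the endpoint term
\[
\beta(x,v)=\eps\int\varphi_{p,v}\,d(\nu_x-\gamma_p).
\]
Since $\varphi_{p,v}=\langle v,u\rangle+hR_{p,v}$, parts (b) and (c) of Lemma \ref{walks} give
\begin{equation}\label{beta}
|\beta|+|\partial_v\beta|\le a:=C_1\Lambda\eps^3\delta ,
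\end{equation}
where $C_1\ge1$ does not depend on $\Lambda$ or $K$. For a nearby separated pair $x,y$, put $p=\iota^+x$, $q=\iota^+y$, $\ell=\dd^+(p,q)$ and
\begin{equation}\label{Hdef}
H(x,y)=\ell+\beta(y,v_q)-\beta(x,v_p).
\end{equation}

\begin{lemma}\label{edges}
Let $w(x,y)=W^\varrho(m_x,m_y)$. If $r^2\le\|x-y\|\le r+2r^2$, then
\begin{equation}\label{edgeeq}
-\eta\ell-h\delta r\le w(x,y)-H(x,y)\le\eta\ell+h\delta r+a\,\mathbf 1_{\{\|x-y\|<r-r^2\}},
\end{equation}
where $\eta=\Lambda\delta(1+CKh)$.
\end{lemma}

\begin{proof}
Let $\dd_\iota(z,z')=\dd(\iota z,\iota z')$ and $\bar w=W^{\dd_\iota}(m_x,m_y)$. Then $\bar w=W^\dd(\nu_x,\nu_y)+O(\eps^\infty)$. We have $\|p-q\|=\|x-y\|+o(r^2)$, so Proposition \ref{transport} applies. By its part (a) and Lemma \ref{walks}(b),
\[
\int\Psi\,d(\nu_y-\nu_x)=I(p,q)+\beta(y,v_q)-\beta(x,v_p)+O(\Lambda\delta h\ell).
\]
Now use parts (b) and (c) of the proposition, with $e=C\Lambda\delta/h$. By \eqref{scales}, the errors in the lower bounds are $o(h\delta r)$. Those in the upper bounds are $o(h\delta r)$ if $\|x-y\|\ge r-r^2$, and are $o(\eps^3\delta)$ in all cases. So $\bar w$ satisfies \eqref{edgeeq} with $C\Lambda\delta h$ in place of $\eta$ and $o(h\delta r)$ in place of $h\delta r$. In particular $\bar w\le(1+h)\ell$.

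To compare $w$ with $\bar w$, let $\Pi$ be any plan from $(m_x-m_y)_+$ to $(m_y-m_x)_+$. The ratio $Q=m_y/m_x$ satisfies
\[
\log Q(z)=\text{const}+\log k(\varrho(y,z)/\eps)-\log k(\varrho(x,z)/\eps).
\]
We may discard the points with $\varrho(x,z)>L\eps$, whose mass is $O(\eps^\infty)$. By the triangle inequality, the difference of the two logarithms is $O((1+\varrho(x,z)/\eps)\ell/\eps)$. The moments of $\varrho(x,\cdot)/\eps$ under $m_x$ are bounded, by Lemma \ref{walks}(b). Hence the total mass of $\Pi$ is at most $C\ell/\eps$.

Suppose that $(z,z')$ is in the support of $\Pi$ and is not separated. Then $Q(z)<1<Q(z')$, while $|\log Q(z)-\log Q(z')|\le CLr^2/\eps$ by \eqref{tiny}. Thus $(m_x-m_y)(z)\le CLr^2\eps^{-1}m_x(z)$, and all such pairs together have $\Pi$-mass at most $CLr^2/\eps$. From \eqref{closeeq} and \eqref{tiny} we get
\[
\left|\int(\varrho-\dd_\iota)\,d\Pi\right|\le\Lambda\delta\int\dd_\iota\,d\Pi+CK\Lambda\delta h\ell+CLr^4/\eps .
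\]
Minimizing over $\Pi$ gives $|w-\bar w|\le\Lambda\delta\bar w+CK\Lambda\delta h\ell+o(h\delta r)$, and the lemma follows.
\end{proof}

The additive error $K\Lambda\delta\eps^3$ in \eqref{closeeq} has become a relative error of order $h\delta$, and has been replaced by the new error $a$, which does not involve $K$. This is why additive errors do not accumulate.

\subsection{From edges to paths}
The next lemma uses only the form of \eqref{edgeeq}.

\begin{lemma}\label{paths}
Let $F$ be one of the metrics $F_t$. Let $\iota^+:X\to\Sigma$ move points by at most $\Lambda'\delta/\eps$, and let $0\le\eta\le\Lambda'\delta$ and $\eps^3\delta\le a\le\Lambda'\eps^3\delta$. Suppose that $|\beta|+|\partial_v\beta|\le a$, and define $\ell$ and $H$ as in \eqref{Hdef}, using $\dd_F$. Let $w$ be a pseudometric on $X$ that satisfies \eqref{edgeeq} for $r^2\le\|x-y\|\le r+2r^2$.

If $h$ is small in terms of $\Lambda'$, then the graph is connected, and the shortest path pseudometric $\varrho^+$ of $w$ satisfies
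\[
|\varrho^+(x,y)-\ell|\le\big((1+h)\eta+C_2h\delta\big)\ell+C_2a,\qquad\ell=\dd_F(\iota^+x,\iota^+y),
\]
for all separated $x,y$. The constant $C_2\geq 1$ does not depend on $\Lambda'$.
\end{lemma}

\begin{proof}
\emph{Upper bound.} For an edge this follows from \eqref{edgeeq}. Otherwise, mark points $p_0=\iota^+x,\dots,p_m=\iota^+y$ in order on a minimizing $F$-geodesic. Take steps with $\|p_i-p_{i-1}\|=r-r^2/2$, and then balance the last two steps so that both lie between $r/4$ and $r-r^2/2$. We have $m\le C\ell/r$. Let $x_0=x$, $x_m=y$ and $x_i=\pi(p_i)$ otherwise. This is a path in the graph, so the graph is connected. All but the last two edges have Euclidean length at least $r-r^2$.

Each $\iota^+x_i$ is within $\Delta'=C\Lambda'\delta/\eps$ of $p_i$. Expand $\ell_i=\dd_F(\iota^+x_{i-1},\iota^+x_i)$ about $(p_{i-1},p_i)$. The first order terms cancel in the sum, by the first variation formula, so $\sum\ell_i\le\ell+Cm\Delta'^2/r$. The incoming and outgoing directions at $\iota^+x_i$ differ by $O(\Delta'/r)$, so the two terms $\beta(x_i,\cdot)$ cancel up to $O(a\Delta'/r)$. Both errors are $o(h\delta r)$ per edge. Hence
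\[
\sum_iH(x_{i-1},x_i)\le(1+o(h\delta))\ell+2a .
\]
Summing \eqref{edgeeq} gives the upper bound.

\emph{Lower bound.} Among shortest paths from $x$ to $y$, take one with the fewest edges. Since $w$ satisfies the triangle inequality, vertices two steps apart are at Euclidean distance greater than $r$. In particular, an edge shorter than $r^2$ has a neighboring edge, and its neighbors are longer than $r-r^2$. Merge each such short edge with a neighbor, which does not increase the sum of $w$. We obtain a chain of $m$ links, each of Euclidean length between $r^2$ and $r+2r^2$.

Let $S$ be the sum of their lengths $\ell_i$. Then $m\le C(1+S/r)$. By \eqref{edgeeq} and \eqref{scales}, $w\ge\ell_i/(1+h)$ on each link. Hence $S\le(1+h)\varrho^+(x,y)$.

Fix $\rho>0$ small compared with the injectivity radii of all the $F_t$. Divide the chain into at most $C(1+S)$ consecutive groups, each with $\sum\ell_i\le\rho/4$. Let a group run from $p$ to $q$ in $\Sigma$. Extend the geodesic from $p$ to $q$ backwards by the length $\rho$ to a point $o$, in any direction if $p=q$, and let $E=\dd_F(o,\cdot)$. Then $E(q)-E(p)=\dd_F(p,q)$, and $E$ is smooth with uniform bounds on the ball of radius $\rho/2$ about $p$. Regarding $\beta$ as a function of direction, put
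\[
\tilde E(z)=E(\iota^+z)+\beta\big(z,\nabla^FE(\iota^+z)\big).
\]

Let $(z,z')$ be a link of the group, and let $\zeta$ be the unit speed geodesic from $\iota^+z$ to $\iota^+z'$. The integral curves of $\nabla^FE$ are also geodesics. By Gronwall's inequality, $|\zeta'-\nabla^FE(\zeta)|$ is therefore comparable along $\zeta$ to its initial value $\alpha$. Strong convexity of $F$ gives $dE(\zeta')\le1-\alpha^2/C$. Hence
\[
\tilde E(z')-\tilde E(z)\le H(z,z')-\frac{\alpha^2\ell_i}C+Ca\alpha\le H(z,z')+\frac{Ca^2}{r^2}.
\]
The last term is $o(h\delta r)$ by \eqref{scales}. The left side telescopes within the group, to at least $\dd_F(p,q)-2a$. Sum over the groups and use \eqref{edgeeq} and $a=o(h\delta)$. We find
\[
\varrho^+(x,y)\ge\ell-(\eta+Ch\delta)S-Ca .
\]
If $\varrho^+(x,y)\ge\ell$ there is nothing to prove. Otherwise $S\le(1+h)\ell$, and the lower bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{deterministic}}
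A smooth Ricci flow on $[0,T]$ extends to a slightly longer interval. We construct $F_t$ on that interval, so that one more step is available when $t_j\le T$.

Fix $K=C_1C_2$. By the last assertion of Proposition \ref{transport} and \eqref{scales}, the metric $w_0$ satisfies the hypotheses of Lemma \ref{paths} with $F=F_0$, $\iota^+=\mathrm{id}$, $\beta=0$, $\eta=0$ and $a=\eps^3\delta$. Thus, for small $h$, the graph is connected and $\varrho_0$ is $1$-close to $F_0$.

Suppose that $\varrho_j$ is $\Lambda$-close to $F_{t_j}$. By Lemma \ref{walks},
\[
\|\iota^+x-x\|\le\Lambda\delta/\eps+C\Lambda\eps\delta=(1+Ch)\Lambda\delta/\eps .
\]
By Lemmas \ref{edges} and \ref{paths}, for separated $x,y$,
\[
|\varrho_{j+1}(x,y)-\ell|\le(1+CKh)\Lambda\delta\ell+K\Lambda\delta\eps^3,\qquad\ell=\dd_{F_{t_{j+1}}}(\iota^+x,\iota^+y).
\]
So $\varrho_{j+1}$ is $(1+C_3h)\Lambda$-close to $F_{t_{j+1}}$, where $C_3$ does not depend on $\Lambda$. Let $\Lambda_*=\exp(C_3(T/\varsigma+1))$, and choose $h_0$ so that all the estimates above hold for $\Lambda\le\Lambda_*$ and $h\le h_0$. By induction, $\varrho_j$ is $\Lambda_*$-close to $F_{t_j}$ whenever $t_j\le T+\varsigma h$.

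Since $\delta/\eps=o(h^2r^2)$, it follows that
\begin{equation}\label{final}
\varrho_j(x,y)=(1+O(h^2))\,\dd_{F_{t_j}}(x,y)\qquad\text{for separated }x,y .
\end{equation}
We have $F_t=(1+O(h))|\cdot|_{g(t)}$, so \eqref{final} and \eqref{tiny} give (a). For a separated edge, $\dd_{F_t}(x,y)=(1+O(r))F_t(x,v)$. Therefore
\[
1-\kappa_j(x,y)=\frac{\varrho_{j+1}(x,y)}{\varrho_j(x,y)}
=\frac{F_{t_{j+1}}(x,v)}{F_{t_j}(x,v)}+O(h^2)
=1-\varsigma h\,\frac{\Ric_{g(t_j)}(v,v)}{|v|^2_{g(t_j)}}+O(h^2),
\]
which is (b).\qed

\section{Random Samples and proof of Theorem \ref{main}}\label{random}

\begin{proof}[Proof of Theorem \ref{main}]
We have $h_n^{16}\ge n^{-1/(d+\sigma/16)}$, which exceeds $C(\log n)^{3/4}n^{-1/d}$ for large $n$. By Theorem \ref{infty} and the Borel--Cantelli lemma, almost surely \eqref{matching} holds for all large $n$. Apply Theorem \ref{deterministic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{singular}]
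The almost sure event just used does not depend on $T$. Let $T<T_*$, and let $M$ exceed the maximum of the operator norm of $\Ric$ on $[0,T]$. By Theorem \ref{main}(b), $\hat T_n(M)>T$ for large $n$.

\v Se\v sum \cite{S05} proved that on a closed manifold the Ricci curvature is unbounded as $t$ approaches a finite maximal time. So there are $t<T_*$ and a $g(t)$-unit vector $v$ with $|\Ric_{g(t)}(v,v)|>M$. By \eqref{matching}, there are edges of length about $r/2$ whose positions and directions converge to those of $v$. Theorem \ref{main}(b), applied on an interval extending slightly past $t$, gives $\hat T_n(M)<T_*$ for large $n$. Now let $T\to T_*$.
\end{proof}

\end{document}
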